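# The area law for locally gapped frustration-free Hamiltonians in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unique ground state of a finite-range, frustration-free, locally gapped spin Hamiltonian obeys the entanglement area law in every spatial dimension. The bound holds for every region and every Rényi index α > 0, with no logarithmic correction. Separated regions also decouple exponentially fast in trace norm, with a prefactor linear in the boundary. Both results need only a gap in the bulk, so gapless edge modes are allowed. The proof expands the ground space projector exactly as a sum of local circuits whose weights decay exponentially in their total number of gates.

## 1. Introduction

Kastoryano and Lucia [KL] studied frustration-free Hamiltonians whose finite-volume restrictions are uniformly gapped, and characterized them by a martingale condition on their ground spaces. One motivation they give is the conjecture that a gap forces an area law. We prove that conjecture for this whole class, in every dimension.

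### 1.1 Setting

Let $\Lambda$ be a rectangular box in $\mathbb Z^D$ or a $D$-dimensional discrete torus, with the $\ell^\infty$ distance. Write $B(u,t)$ for the ball of radius $t$ in $\Lambda$. For $A\subset\Lambda$, put
$$A^{+t}=\{u:\operatorname{dist}(u,A)\le t\},\qquad \partial A=\{u\in A:\operatorname{dist}(u,\Lambda\setminus A)=1\}.$$
Up to factors depending on $D$, $|\partial A|$ is the number of lattice edges leaving $A$.

Each site carries a Hilbert space of dimension at most $d$, where $d\ge2$. The Hamiltonian is
$$H=\sum_{X\in\mathcal X}h_X,\qquad 0\le h_X\le 1 .$$
Here $\mathcal X$ is a set of nonempty subsets of $\Lambda$ of diameter at most $r$, with $r\ge1$, and $h_X$ is supported on $X$. We assume throughout that $H$ is **frustration free**, that is, $\ker H\ne0$. Put $H_B=\sum_{X\subset B}h_X$, let $P_B$ project onto $\ker H_B$, and let $P=P_\Lambda$.

We say $H$ has **local gap** $\gamma\in(0,1]$ if, for every ball $B$, the operator $H_B$ has no eigenvalue in $(0,\gamma)$. The gap assumptions of [KL] and [AAG2] imply this. We need only the following weaker condition, which says that the energy of an in-gap state lies away from the centre of the ball.

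**Definition.** Let $\gamma\in(0,1]$, and let $\delta(\ell)\ge0$ tend to zero as $\ell\to\infty$, at any rate. We say $H$ has **bulk gap** $(\gamma,\delta)$ if
$$\langle v,H_{B(u,\ell)}v\rangle\le\delta(\ell)\,\langle v,H_{B(u,2\ell)}v\rangle \tag{1}$$
for all $u$ and $\ell$, and all $v$ in the span of the eigenvectors of $H_{B(u,2\ell)}$ with eigenvalue below $\gamma$.

A local gap gives a bulk gap with $\delta=0$.

### 1.2 Results

In the three theorems, $H$ is frustration free with bulk gap $(\gamma,\delta)$. Constants depend only on $D,d,r,\gamma,\delta$ and on their displayed subscripts.

For a unit vector $\psi$, let $\rho_A$ be its reduced state on $A$. The Rényi entropy $S_\alpha(\rho)=(1-\alpha)^{-1}\log\operatorname{tr}\rho^\alpha$ is nonincreasing in $\alpha$, and $S_1$ is the von Neumann entropy.

**Theorem 1 (area law).** Let $0<\alpha<1/2$. For every $A\subset\Lambda$ and every unit vector $\psi\in\ker H$,
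$$S_\alpha(\rho_A)\le C_\alpha|\partial A|+\frac{\log\dim\ker H}{1-2\alpha}.$$
In particular, a unique ground state satisfies $S_\alpha(\rho_A)=O(|\partial A|)$ for every fixed $\alpha>0$, including $\alpha=1$. Whatever the degeneracy, for each $A$ there is a ground state with $S_\alpha(\rho_A)\le C_\alpha|\partial A|$.

**Theorem 2 (decoupling).** Let $\psi$ be the unique ground state. For all disjoint nonempty $A,Z\subset\Lambda$,
$$\|\rho_{AZ}-\rho_A\otimes\rho_Z\|_1\le C\,|\partial A|\,e^{-\operatorname{dist}(A,Z)/\xi}.$$
The same holds for any ground state of a degenerate $H$, provided $POP$ is a multiple of $P$ for every operator $O$ on $A$.

By continuity of the conditional entropy [W], the mutual information is then at most $C'|A|^2e^{-\operatorname{dist}(A,Z)/2\xi}$, however large $Z$ is.

Theorem 1 follows from a statement about the projector itself.

**Theorem 3.** Let $0<p\le1$. For every $A\subset\Lambda$ there are operators $U_i$ on $A$ and $U_i'$ on $\Lambda\setminus A$ such that
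$$P=\sum_iU_i\otimes U_i',\qquad \sum_i\big(\|U_i\|\,\|U_i'\|\big)^p\le e^{C'_p|\partial A|}.$$

### 1.3 Earlier work

In one dimension the area law is due to Hastings [H]. It was sharpened using approximate ground state projectors in [ALV, AKLV], and extended to degenerate ground spaces in [ALVV, Ab].

In two dimensions, Anshu, Arad and Gosset [AAG1, AAG2] treated locally gapped frustration-free systems. They obtained entropy $n^{1+o(1)}$ across a straight cut of length $n$, and posed the extension to higher dimensions as an open problem. A 2026 preprint of OpenAI [O] proves the two-dimensional von Neumann area law from a global gap alone, allowing frustration.

For $D\ge3$, the known area laws need further input. Examples are local topological order [MZ], bounds on the density of states or the heat capacity [Ma, BC], compatibility of ground states along a growing family [C], a gapped path to a state already known to obey an area law [VMV], and two-body qubit interactions [BOE]. The general frustration-free bound of [ALV] is of order $|\partial A|^2$ up to logarithms. To my knowledge, a local gap was not known to imply even a sub-volume bound for cubes in three dimensions.

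Theorem 1 settles the higher-dimensional problem of [AAG2]. For $\alpha<1$ it is new in two dimensions as well. Kuwahara [K] has constructed, for each $\alpha<1$ and $D\ge2$, globally gapped Hamiltonians whose unique ground states have volume-law $S_\alpha$. So Theorem 1 cannot be extended, as stated, to all globally gapped Hamiltonians.

The exponential clustering theorem [HK, NS] controls product observables. Converting it to a trace-norm bound costs a factor exponential in $|A|$. Theorem 2 replaces this factor by $|\partial A|$.

### 1.4 Idea of the proof

We write $P=\lim L^n$, where $L$ is a bounded-depth circuit of contractions $G_x=1-\phi_x^2$ on large overlapping blocks. The operator $\phi_x$ detects energy in block $x$, and we call it a *flag*.

The gap gives an exact local identity. A flag standing to the left of $L$ can be replaced by a small local operator and a nearby flag on the right. We expand all the other factors of $L$ as $1-\phi_x^2$, and every nonidentity factor then also has a flag nearby on the right. So the gates used in one round are paid for by small factors in the next. The resulting weights decay exponentially in the *number of gates*. A direct use of the gap would give decay only in the depth.

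Each circuit in this expansion crosses one of many parallel cuts only a few times, which gives Theorem 3.

The choice among parallel cuts comes from [ALV, AKLV]. The expansion extends the telescoping behind Sherstov's robust polynomial [S]. That polynomial was used for ground states in [AAG1, AAG2], and [AAG2] argued that approximations of linear degree should imply area laws. Deriving a convergent expansion from a finite-size condition follows the classical theory of complete analyticity [DS, OP]. The absorption of gates outside a light cone is used as in [KL].

## 2. Blocks and the local identity

Fix an integer $l\ge r$, to be chosen in Lemma 5. Let $V\subset\Lambda$ be a maximal set of sites at pairwise distance greater than $l$. Every site is within distance $l$ of $V$. For $x\in V$ put
$$B_x=B(x,4l),\qquad B_x^\circ=B(x,2l),\qquad H_x=H_{B_x}.$$

Call distinct $x,y\in V$ *neighbours* if $B_x\cap B_y\ne\emptyset$, and let $\operatorname{dist}_V$ be the resulting graph distance. A $\operatorname{dist}_V$-ball of radius $k$ has at most $(16k+1)^D$ points. Indeed, it lies in a ball of $\Lambda$ of radius $8kl$, which can be divided into that many cells of diameter at most $l$.

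Define the following constants, **which depend only on $D$**:
$$J=17^D,\qquad a=5J+1,\qquad b=(16a+1)^D,\qquad \kappa=b^{\,b}.$$
Choose a colouring $c:V\to\{0,\dots,J-1\}$ in which neighbours have different colours. For times $\tau_0\ge\dots\ge\tau_{J-1}\ge1$, also chosen in Lemma 5, put
$$G_x=e^{-\tau_{c(x)}H_x},\qquad \phi_x=(1-G_x)^{1/2}.$$
Both are positive contractions supported on $B_x$.

Products indexed by subsets of $V$ are ordered with smaller colours on the right. Factors of equal colour have disjoint supports. Write
$$G_T=\prod_{x\in T}G_x,\qquad \phi_T=\prod_{x\in T}\phi_x,\qquad L=G_V.$$

We have $LP=PL=P$. If $\|Lv\|=\|v\|$, then each $G_x$ in turn fixes $v$. Every $X\in\mathcal X$ lies in some block, so this forces $v\in\ker H$. Hence $\|L(1-P)\|<1$ and
$$L^n\to P. \tag{2}$$

For $x\in V$ define
$$N(x)=\{y\in V:\operatorname{dist}_V(x,y)\le J-c(y)\},\qquad \widehat B_x=\bigcup_{y\in N(x)}B_y .$$
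The set $N(x)$ contains $x$ and its neighbours, and $|N(x)|\le b-2$. It is *closed downward*: if $y\in N(x)$, then every neighbour of $y$ of smaller colour is in $N(x)$.

Put $R=(16J+8)l$, so that $\widehat B_x\subset B(x,R/2)$. A **gate** is an operator of norm at most one supported in some $\widehat B_x$. Its support has diameter at most $R$ and contains at most $(R+1)^D$ sites.

Let $g=g(D,r)\ge1$ bound the number of members of $\mathcal X$ that meet a given member, itself included.

**Lemma 4.** Let $\mathcal Y'\subset\mathcal Y\subset\mathcal X$. Let $\theta:\mathcal Y\to(0,\infty)$ satisfy $\theta(X)\le e\,\theta(Y)$ whenever $X\cap Y\neq\emptyset$. Put $K=\sum_{X\in\mathcal Y}\theta(X)h_X$ and $H'=\sum_{Y\in\mathcal Y'}h_Y$. Then for $t\ge0$,
$$e^{-tH'}Ke^{-tH'}\le e^{4gt}K .$$

*Proof.* If $X\cap Y=\emptyset$, then $h_Xh_Y\ge0$. For any pair,
$$-(h_Xh_Y+h_Yh_X)\le h_X^2+h_Y^2\le h_X+h_Y.$$
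Therefore
$$-(H'K+KH')\le\sum_{X,Y\in\mathcal Y:\ X\cap Y\ne\emptyset}\theta(X)(h_X+h_Y)\le(1+e)gK\le4gK.$$
Apply Grönwall's inequality to $\langle e^{-tH'}v,Ke^{-tH'}v\rangle$. ∎

The next lemma is the only place where the gap is used.

**Lemma 5 (local identity).** For every $\varepsilon\in(0,1)$ one can choose $l$ and the times $\tau_c$, depending only on $\varepsilon,D,r,\gamma,\delta$, so that for every $x\in V$,
$$\phi_x\,G_{N(x)}=\sum_{y\in N(x)}E_{xy}\,\phi_y, \tag{3}$$
where each $E_{xy}$ is supported in $\widehat B_x$ and $\|E_{xy}\|\le\varepsilon$.

*Proof.* For a parameter $\tau\ge1$, set $\tau_c=\tau(1+8g/\gamma)^{J-1-c}$. Then
$$4g\sum_{c'>c}\tau_{c'}\le\gamma\tau_c/2. \tag{4}$$
Write $N=N(x)$ and work in the Hilbert space of $\widehat B_x$. Fix a vector $v$ and put $\sigma=\sum_{y\in N}\|\phi_yv\|$.

*Step 1: elementary bounds.* Let $W$ be a product of distinct operators $G_y$ with $y\in N$. Telescoping gives $\|(1-W)v\|\le\sum_{y\in N}\|(1-G_y)v\|\le\sigma$. Hence
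$$\|\phi_yWv\|\le2\sigma\qquad(y\in N). \tag{5}$$

For $s\ge0$ and $t\ge1$ we have
$$\tfrac12\min(s,1)\le1-e^{-ts}\le ts,\qquad se^{-ts}\le\min(s,1).$$
Put $n_l=g(8l+1)^D$, so that $n_l\ge\max(1,\|H_y\|)$. The scalar inequalities give
$$\phi_y^2\le\tau_0H_y,\qquad H_y\le2n_l\,\phi_y^2,\qquad H_yG_y\le2\phi_y^2. \tag{6}$$

*Step 2: a block removes energy from its interior.* Let $z\in N$, and let $Q$ be the spectral projector of $H_z$ for $[0,\gamma)$. By (1) and $H_{B_z^\circ}\le H_z$,
$$H_{B_z^\circ}\le2QH_{B_z^\circ}Q+2(1-Q)H_{B_z^\circ}(1-Q)\le2\delta(2l)\,QH_z+2(1-Q)H_z .$$
Multiply by $G_z$ on both sides and use the last inequality in (6). This gives
$$G_zH_{B_z^\circ}G_z\le4\big(\delta(2l)+e^{-\gamma\tau_{c(z)}}\big)\phi_z^2. \tag{7}$$

*Step 3: later blocks restore little of that energy.* Let $\mathcal Y$ consist of the $X\in\mathcal X$ contained in some $B_y$ with $y\in N$. For $z$ equal to $x$ or to a neighbour of $x$, define
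$$K_z=\sum_{X\in\mathcal Y}e^{-\operatorname{dist}(X,B(z,l))/r}\,h_X .$$
These weights satisfy the hypothesis of Lemma 4. Each $X\subset B_x$ meets $B(z,l)$ for one of these $z$, and there are at most $J$ of them. If $X\not\subset B_z^\circ$, then $\operatorname{dist}(X,B(z,l))\ge l-r$. Thus
$$H_x\le\sum_zK_z,\qquad K_z\le H_{B_z^\circ}+e^{1-l/r}\sum_{y\in N}H_y. \tag{8}$$

Fix such a $z$. Write $G_N=W_+G_zW_-$, where $W_+$ consists of the factors of colour larger than $c(z)$. The factors of one colour $c'$ multiply to $e^{-\tau_{c'}H'}$, with $H'$ as in Lemma 4. So (4) gives
$$W_+^*K_zW_+\le e^{\gamma\tau_{c(z)}/2}K_z.$$
Evaluate this on $G_zW_-v$ and use (5)–(8):
$$\langle G_Nv,K_zG_Nv\rangle\le e^{\gamma\tau_{c(z)}/2}\Big[16\big(\delta(2l)+e^{-\gamma\tau_{c(z)}}\big)+8bn_le^{1-l/r}\Big]\sigma^2 .$$

Now sum over $z$. Since $\phi_x^2\le\tau_0\sum_zK_z$ and $\sigma^2\le b\sum_y\|\phi_yv\|^2$, we obtain
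$$\|\phi_xG_Nv\|^2\le\eta\sum_{y\in N}\|\phi_yv\|^2, \tag{9}$$
where
$$\eta=bJ\tau_0\Big[16e^{-\gamma\tau/2}+e^{\gamma\tau_0/2}\big(16\delta(2l)+8bn_le^{1-l/r}\big)\Big].$$

*Step 4: choice of parameters.* The ratio $\tau_0/\tau$ is fixed. First choose $\tau$ so that $16bJ\tau_0e^{-\gamma\tau/2}\le\varepsilon^2/2$. Then choose $l$ so large that $\eta\le\varepsilon^2$.

By (9), the linear map $(\phi_yv)_{y\in N}\mapsto\phi_xG_Nv$ is well defined and has norm at most $\varepsilon$. Its domain is a subspace of the direct sum of $|N|$ copies of the Hilbert space of $\widehat B_x$. Extend it by zero on the orthogonal complement, and let $E_{xy}$ be its components. ∎

## 3. An expansion with decay in the number of gates

Fix $\varepsilon$ and the parameters given by Lemma 5. Call $S\subset V$ **sparse** if distinct points of $S$ have $\operatorname{dist}_V\ge2J+2$. The sets $\widehat B_x$, $x\in S$, are then pairwise disjoint. Put $N(S)=\bigcup_{x\in S}N(x)$.

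Since $N(S)$ is closed downward, each of its factors in $L$ commutes with every factor outside $N(S)$ that stands to its right. Hence $L=G_{V\setminus N(S)}G_{N(S)}$. Also, $\phi_x$ commutes with $G_y$ for $y\notin N(x)$. For sparse $S$, identity (3) therefore gives
$$\phi_SL=G_{V\setminus N(S)}\sum_f\prod_{x\in S}E_{xf(x)}\phi_{f(x)}, \tag{10}$$
where $f$ ranges over all choices of $f(x)\in N(x)$ for $x\in S$.

A **move** is a triple $\mu=(S,T,f)$, where $S$ is sparse, $T\subset V\setminus N(S)$, and $f$ is such a choice. Its *input* is $\operatorname{in}\mu=S$. The move is *trivial* if $S=T=\emptyset$. Substituting $G_t=1-\phi_t^2$ in (10) expresses $\phi_SL$ as the sum, over all moves with input $S$, of
$$(-1)^{|T|}\prod_{t\in T}\phi_t^2\ \prod_{x\in S}E_{xf(x)}\phi_{f(x)}. \tag{11}$$

**Lemma 6.** To every move $\mu=(S,T,f)$ one can assign a sparse set $\operatorname{out}\mu$ and an operator $M_\mu$ such that (11) equals $M_\mu\,\phi_{\operatorname{out}\mu}$ and the following hold.

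1. Every point of $S\cup T$ is within $\operatorname{dist}_V$-distance $a$ of $\operatorname{out}\mu$. If $T=\emptyset$, then $\operatorname{out}\mu\subset f(S)$.
2. Up to sign, $M_\mu$ is a product of at most $b\,|\operatorname{out}\mu|$ gates whose norms multiply to at most $\varepsilon^{|S|}$.
3. At most $\kappa^{|S'|}$ moves have a given output $S'$. Only the trivial move has empty output.

*Proof.* Let $T_0$ be the set of $t\in T$ that have no neighbour of smaller colour in $T$ and satisfy $\operatorname{dist}_V(t,S)\ge J+2$. Put $\mathcal E=T_0\cup f(S)$.

For each $z\in\mathcal E$, the corresponding factor $\phi_z$ in (11) commutes with everything to its right. For $z\in T_0$ this follows from the definition of $T_0$. For $z\in f(S)$ it follows because the sets $\widehat B_x$, $x\in S$, are disjoint.

Let $\operatorname{out}\mu$ be a maximal sparse subset of $\mathcal E$, chosen by any fixed rule. For each $z\in\operatorname{out}\mu$, move one factor $\phi_z$ to the right end of (11). Let $M_\mu$ be what remains.

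Starting from any $t\in T$, pass repeatedly to a neighbour in $T$ of smaller colour. This stops within $J-1$ steps. The final point is either in $T_0$ or within distance $J+1$ of $S$, and each point of $S$ is within distance $J$ of $f(S)$. So every point of $S\cup T$ is within distance $3J$ of $\mathcal E$. By maximality, every point of $\mathcal E$ is within distance $2J+1$ of $\operatorname{out}\mu$. This proves item 1.

Item 1 gives $|S|+|T|\le b\,|\operatorname{out}\mu|$. The operator $M_\mu$ has one gate for each point of $S\cup T$, and the gates attached to $S$ have norm at most $\varepsilon$. This proves item 2.

Given the output $S'$, the set $S\cup T$ lies in a fixed set of at most $b|S'|$ points. Each of these points is unused, or in $T$, or in $S$ with one of at most $b-2$ values of $f$. This leaves at most $b^{b|S'|}=\kappa^{|S'|}$ moves, which proves item 3. ∎

A **history** is a finite sequence $\omega=(\mu_1,\dots,\mu_n)$ of nontrivial moves such that $\operatorname{in}\mu_i=\operatorname{out}\mu_{i+1}$ for $i<n$ and $\operatorname{in}\mu_n=\emptyset$. Put
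$$S_\omega=\operatorname{out}\mu_1,\qquad|\omega|=\sum_i|\operatorname{out}\mu_i|,\qquad M_\omega=M_{\mu_n}\cdots M_{\mu_1}.$$
We include the empty history, with $S_\omega=\emptyset$, $|\omega|=0$ and $M_\omega=1$. Every other history has $S_\omega\ne\emptyset$.

**Proposition 7.** Up to sign, $M_\omega$ is a product of at most $b|\omega|$ gates whose norms multiply to at most $\varepsilon^{|\omega|-|S_\omega|}$. For every sparse $S$ and every $0<s\le1/(2\kappa)$,
$$\sum_{\omega:\,S_\omega=S}2^{|\omega|}s^{|\omega|-|S|}\le(2\kappa)^{|S|}. \tag{12}$$
If $\varepsilon\le1/(2\kappa)$, then
$$P=\sum_\omega M_\omega\,\phi_{S_\omega}, \tag{13}$$
and the series converges absolutely.

*Proof.* The first claim follows from Lemma 6(2), because $\sum_i|\operatorname{in}\mu_i|=|\omega|-|S_\omega|$.

Let $z_n(S)$ be the sum of $\kappa^{-|\omega|}$ over histories with at most $n$ moves and $S_\omega=S$. Then $z_n(\emptyset)=1$. For $S\neq\emptyset$ we have $z_0(S)=0$ and
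$$z_{n+1}(S)=\kappa^{-|S|}\sum_{\mu:\ \operatorname{out}\mu=S}z_n(\operatorname{in}\mu).$$
By Lemma 6(3) and induction, $z_n(S)\le1$. Since $2^{|\omega|}s^{|\omega|-|S|}\le(2\kappa)^{|S|}\kappa^{-|\omega|}$, inequality (12) follows.

We next show by induction that $L^n$ is the sum of $M_\omega\phi_{S_\omega}$ over histories with at most $n$ moves. This holds for $n=0$. Multiply on the right by $L$ and use
$$\phi_{S_\omega}L=\sum_{\mu:\ \operatorname{in}\mu=S_\omega}M_\mu\phi_{\operatorname{out}\mu}.$$
Placing a nontrivial $\mu$ at the start of $\omega$ produces every nonempty history with at most $n+1$ moves exactly once. The trivial move occurs only for empty $\omega$, and it reproduces the empty history. This completes the induction.

Finally, (12) with $s=\varepsilon$ gives absolute convergence, and (2) gives (13). ∎

## 4. Proof of Theorem 3

We use the expansion in matrix units. An operator $O$ on $\mathcal H_1\otimes\mathcal H_2$ equals $\sum_{i,j}|i\rangle\langle j|\otimes O_{ij}$. This is a sum of $(\dim\mathcal H_1)^2$ product operators, each of norm at most $\|O\|$.

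Put
$$m=\big\lceil2(b+1)(R+1)^D\log_2d\big\rceil .$$
The parameters are chosen in the order $\kappa,\varepsilon,l,m$, and none of them depends on $A$ or $\Lambda$.

**Lemma 8.** Let $A'\subset\Lambda$ be nonempty. Let $W$ be a product of at most $(b+1)n$ gates whose norms multiply to at most $w$. Then for some $j\in\{0,\dots,m-1\}$, the operator $W$ is a sum of at most $2^n$ terms $U\otimes U'$, where $U$ acts on $A'^{+jR}$, $U'$ acts on its complement, and $\|U\|\|U'\|\le w$.

*Proof.* The function $\operatorname{dist}(\cdot,A')$ varies by at most $R$ on the support of a gate. So each gate crosses at most one of the $m$ cuts, and some cut is crossed by at most $(b+1)n/m$ gates. Expand each of those gates in matrix units across that cut, and multiply out. The number of terms is at most $d^{2(R+1)^D(b+1)n/m}\le2^n$. ∎

The theorem is trivial for $A=\emptyset$ and $A=\Lambda$. Otherwise put
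$$\Pi=P_A\otimes P_{\Lambda\setminus A},\qquad F=\{x\in V: B_x\text{ meets both }A\text{ and }\Lambda\setminus A\}.$$
Balls are connected, so each block indexed by $F$ contains a point of $\partial A$. Each site lies in at most one block of each colour. Hence
$$|F|\le J|\partial A|.$$

If $x\notin F$, then $H_x\Pi=0$, so $G_x\Pi=\Pi$ and $\phi_x\Pi=0$. The flags of a sparse set commute. Therefore, for sparse $S$, we have $\phi_S\Pi=0$ unless $S\subset F$.

Choose $\varepsilon=(2\kappa)^{-1/p}$. Since $P=P\Pi$, equation (13) gives
$$P=\sum_{\omega:\ S_\omega\subset F}M_\omega\phi_{S_\omega}\Pi .$$

The operator $M_\omega\phi_{S_\omega}$ has at most $(b+1)|\omega|$ gates. Apply Lemma 8 to it with $A'=A$ and $n=|\omega|$. This gives at most $2^{|\omega|}$ terms of norm at most $\varepsilon^{|\omega|-|S_\omega|}$, each a product across the boundary of some $A^{+jR}$ with $j<m$.

Every site of $A^{+jR}\setminus A$ is within distance $mR$ of $\partial A$, so there are at most $(2mR+1)^D|\partial A|$ such sites. Expand each term in matrix units on these sites. The resulting terms are products across the cut $A\,|\,\Lambda\setminus A$, with the same norm bound. Multiplication by $\Pi$ preserves both properties.

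By (12) with $s=\varepsilon^p$, the sum of the $p$-th powers of the norms of all these terms is at most
$$d^{2(2mR+1)^D|\partial A|}\sum_{S\subset F}(2\kappa)^{|S|}\le\Big[d^{2(2mR+1)^D}(1+2\kappa)^J\Big]^{|\partial A|}.$$
This proves Theorem 3. ∎

## 5. Proof of Theorem 1

Put $p=2\alpha<1$, $\Theta=e^{C'_p|\partial A|}$ and $\nu=\dim\ker H$. For a vector $v$, let $s_1(v)\ge s_2(v)\ge\cdots$ be its Schmidt coefficients across $A\,|\,\Lambda\setminus A$, and put $\|v\|_p^p=\sum_is_i(v)^p$. The coefficient $s_1(v)$ is the largest overlap of $v$ with a unit product vector.

We use the standard inequality $\|v+v'\|_p^p\le\|v\|_p^p+\|v'\|_p^p$ for Schatten quasi-norms with $0<p\le1$ [Mc]. Together with Theorem 3, it gives
$$\|P\chi\|_p^p\le\Theta\qquad\text{for every unit product vector }\chi. \tag{14}$$

We now choose a basis of $\ker H$ as in Auerbach's lemma. Take unit product vectors $\chi_1,\dots,\chi_\nu$ that maximize $|\det(P\chi_1,\dots,P\chi_\nu)|$, with the determinant computed in $\ker H$. Product vectors span the whole space, so the maximum is positive and the $P\chi_j$ form a basis. Let $y_1,\dots,y_\nu\in\ker H$ be the dual basis.

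By Cramer's rule and maximality, $|\langle y_j,\chi\rangle|=|\langle y_j,P\chi\rangle|\le1$ for every unit product vector $\chi$. Thus $s_1(y_j)\le1$.

Let $Y=\max_j\|y_j\|$. Every $v\in\ker H$ equals $\sum_j\langle y_j,v\rangle P\chi_j$, so (14) gives
$$\|v\|_p^p\le\nu\Theta\,Y^p\|v\|^p. \tag{15}$$
Apply this to a vector $y_j$ of norm $Y$. Its Schmidt coefficients are at most one, so
$$Y^2\le\|y_j\|_p^p\le\nu\Theta\,Y^{2p}.$$
Hence $Y\le(\nu\Theta)^{1/(2-2p)}$. For a unit vector $\psi\in\ker H$, inequality (15) now gives $\|\psi\|_p^p\le(\nu\Theta)^{(2-p)/(2-2p)}$. Therefore
$$S_\alpha(\rho_A)=\frac{\log\|\psi\|_p^p}{1-p/2}\le\frac{\log\Theta+\log\nu}{1-p}.$$
This is the stated bound, with $C_\alpha=C'_{2\alpha}/(1-2\alpha)$. Larger Rényi indices follow by monotonicity.

For the last assertion, let $\chi$ be a unit product vector that maximizes $\beta=\|P\chi\|$, and put $\psi=P\chi/\beta$. Then $s_1(\psi)\le\beta$, and $\|\psi\|_p^p\le\Theta\beta^{-p}$ by (14). So
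$$1\le\beta^{2-p}\|\psi\|_p^p\le\Theta\beta^{2-2p}.$$
This gives $\|\psi\|_p^p\le\Theta^{(2-p)/(2-2p)}$, and hence $S_\alpha(\rho_A)\le C_\alpha|\partial A|$. ∎

## 6. Proof of Theorem 2

Keep $\Pi$, $F$ and the formula for $m$ from Section 4, and now take
$$\varepsilon=\frac1{16\kappa b^3}.$$
We first apply $k$ unexpanded rounds of $L$ to $\Pi$. These act only near $A$ and make all the flags small. We then expand the remaining rounds.

**Lemma 9.** If $U$ is supported in $A^{+t}$ and $T\subset V$, then $G_TU\Pi=G_{T'}U\Pi$ for some $T'\subset T$ whose blocks all lie in $A^{+(t+8lJ)}$.

*Proof.* Apply the colours in increasing order. Suppose that, before colour $c$, the operator built so far is supported in $A^{+(t+8lc)}$. A factor of colour $c$ whose block misses this set commutes with that operator and fixes $\Pi$, so it can be dropped. The other blocks of colour $c$ lie in $A^{+(t+8l(c+1))}$. ∎

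**Lemma 10.** Let $k\ge1$. For each nonempty sparse $S$ there is an operator $U_k(S)$, supported in $A^{+(3k+1)R}$, such that $\phi_SL^k\Pi=U_k(S)\Pi$. These operators satisfy
$$\sum_{S\ne\emptyset}(2\kappa)^{|S|}\|U_k(S)\|\le\exp\big(b|F|\,2^{1-k}\big)-1. \tag{16}$$

*Proof.* Set $U_0(S)=\phi_S$ if $S\subset F$, and $U_0(S)=0$ otherwise. We construct $U_k$ by induction, with the additional property that $U_k(S)=0$ unless every point of $S$ is within $\operatorname{dist}_V$-distance $ak$ of $F$.

Write $S_f=\operatorname{out}(S,\emptyset,f)$. By (10) and Lemma 6,
$$\phi_SL^{k+1}\Pi=G_{V\setminus N(S)}\,U\,\Pi,\qquad U=\sum_fM_{(S,\emptyset,f)}\,U_k(S_f).$$
By Lemma 6(1), $U=0$ unless every point of $S$ is within distance $a(k+1)$ of $F$. In that case the operators $M_{(S,\emptyset,f)}$, which act on $\bigcup_{x\in S}\widehat B_x$, are supported within distance
$$4l+8la(k+1)+R/2\le3(k+1)R+(8J+8)l$$
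of $A$. By the induction hypothesis, the right side also bounds the distance from $A$ for the support of $U$. Lemma 9 now gives $U_{k+1}(S)=G_{T'}U$, supported in $A^{+(3k+4)R}$. There are at most $b^{|S|}$ choices of $f$, so
$$\|U_{k+1}(S)\|\le(b\varepsilon)^{|S|}\max_f\|U_k(S_f)\| .$$

Iterate this bound. If $U_k(S)\ne0$, there are nonempty sets $S=S_k,S_{k-1},\dots,S_0$, with $S_0\subset F$, such that
$$\|U_k(S)\|\le(b\varepsilon)^{|S_1|+\dots+|S_k|}.$$
By Lemma 6(1), each of two consecutive sets lies within distance $a$ of the other.

Fix one such chain for each $S$, and put $\Gamma_S=\{(x,i):1\le i\le k,\ x\in S_i\}$. The set $\Gamma_S$ determines $S$, and
$$(2\kappa)^{|S|}\|U_k(S)\|\le(2\kappa b\varepsilon)^{|\Gamma_S|}.$$

In $V\times\{1,\dots,k\}$, join $(x,i)$ to $(y,i+1)$ when $\operatorname{dist}_V(x,y)\le a$. This graph has degree at most $2b$. Each connected component of $\Gamma_S$ meets all $k$ levels. So it has at least $k$ vertices, and it contains one of the at most $b|F|$ vertices $(x,1)$ with $\operatorname{dist}_V(x,F)\le a$.

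A given vertex lies in at most $(2b)^{2n}$ connected sets of size $n$, as one sees by walking around a spanning tree. Give a set of size $n$ the weight $(2\kappa b\varepsilon)^n$. The total weight of all possible components is then at most
$$b|F|\sum_{n\ge k}(8\kappa b^3\varepsilon)^n=b|F|\,2^{1-k}.$$
Summing the product of the weights over all nonempty collections of distinct components gives (16). ∎

*Proof of Theorem 2.* Let $O$ act on $A\cup Z$ with $\|O\|\le1$. Write $O=\sum_iO_iO_i'$, with $O_i$ on $A$ and $O_i'$ on $Z$. Define the linear functional
$$\Phi(W)=\sum_i\langle\psi,\,O_i'\,W\,\Pi\,O_i\,\psi\rangle=\sum_i\langle\psi,\,O_i'\,W\,P_A\,O_i\,\psi\rangle .$$
The two expressions agree because $P_{\Lambda\setminus A}$ commutes with $O_i$ and fixes $\psi$.

Suppose $W=U\otimes U'$ is a product across a cut that has $A$ on the side of $U$ and $Z$ on the side of $U'$. Then $U$ commutes with $O_i'$, and $U'$ commutes with $P_AO_i$. The sum over $i$ therefore reassembles $O$, and
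$$|\Phi(U\otimes U')|=|\langle\psi,UP_AOU'\psi\rangle|\le\|U\|\,\|U'\|. \tag{17}$$

Let $k$ be the largest integer with $(3k+m)R<\operatorname{dist}(A,Z)$, and assume first that $k\ge1$. By Lemma 9, $L^k\Pi=G\,\Pi$, where $G$ is a product of operators $G_y$ supported in $A^{+kR}$. The operator $GP_A$ commutes with each $O_i'$, and its adjoint fixes $\psi$. Hence
$$\Phi(L^k)=\operatorname{tr}(O\rho_{AZ}).$$
The hypothesis of the theorem gives $PO_i\psi=\langle\psi,O_i\psi\rangle\psi$. Since $P\Pi=P$, it follows that
$$\Phi(P)=\operatorname{tr}\big(O\,\rho_A\otimes\rho_Z\big).$$

Multiply (13) on the right by $L^k\Pi$, and use $PL^k=P$ and Lemma 10. The empty history contributes $L^k\Pi$, so
$$\Phi(P)-\Phi(L^k)=\sum_{\omega\text{ nonempty}}\Phi\big(M_\omega\,U_k(S_\omega)\big).$$

Apply Lemma 8 to $M_\omega$, with $A'=A^{+(3k+1)R}$ and $n=|\omega|$. Each of the $m$ cuts has $A$ and the support of $U_k(S_\omega)$ on one side, and $Z$ on the other. By (17),
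$$\big|\Phi\big(M_\omega U_k(S_\omega)\big)\big|\le2^{|\omega|}\varepsilon^{|\omega|-|S_\omega|}\,\|U_k(S_\omega)\|.$$
Sum over $\omega$ using (12) and (16), and take the supremum over $O$. With $t=2bJ|\partial A|\,2^{-k}$, we obtain
$$\|\rho_{AZ}-\rho_A\otimes\rho_Z\|_1\le\min(2,\,e^t-1)\le2t.$$

If $k<1$, then $t\ge1$ and the bound $2t$ holds trivially. In both cases $k\ge\operatorname{dist}(A,Z)/(3R)-m/3-1$. This proves the theorem with $\xi=3R/\log2$. ∎

## 7. Remarks

**One scale suffices.** Condition (1) was used only for $\ell=2l$, where $l$ does not depend on $\Lambda$. For fixed $\alpha$, Theorem 1 is therefore a finite-size criterion for the area law.

**Size of the constants.** Under a local gap, Lemma 5 holds with $l=O\big(\gamma^{-J}\log(2/(\gamma\varepsilon))\big)$. For fixed $D$ and $r$, and $\alpha\le1/4$, the constant $C_\alpha$ is thus bounded by a polynomial in $1/\gamma$, $1/\alpha$ and $\log d$. The degree has not been optimized.

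**Low-rank approximations.** For $p<1$, keeping the largest terms in Theorem 3 approximates $P$ to any error $\eta\in(0,1)$ by an operator whose Schmidt rank satisfies
$$\log\operatorname{rank}\le\frac{C'_p|\partial A|+p\log(1/\eta)}{1-p}.$$
At $\log(1/\eta)\asymp|\partial A|$ this is $O(|\partial A|)$. Under a global gap alone, the worst case in that regime is of order $|\partial A|^{4/3}$ up to logarithms [K].

**What remains open.** For $D\ge3$, we do not prove the von Neumann area law for general frustrated Hamiltonians, or from a global gap alone.
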